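\documentclass{amsart}
\usepackage{amssymb,mathtools,smfthm}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\an}{\mathrm{an}}
\title{Isocrystals and Shafarevich maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the regular functions on the open Newton stratum of an $F$-isocrystal on a smooth projective variety.
For a semisimple $F$-isocrystal defined over a finite field, we show that they define a generically projective morphism, unless the monodromy has a factor of Shimura type.
This is a generic form, in positive characteristic, of theorems of Baily--Borel and Griffiths.
We deduce criteria for the Newton polygon to jump along a big divisor, and for the Griffiths bundle of a family to be big.
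\end{abstract}
\maketitle

\section*{Introduction}

A polarised variation of Hodge structure forces positivity on its base.
Griffiths attached to it a line bundle, which on a projective base is big as soon as the period map is generically finite \cite{Gri}.
For an integral variation, the sections of this bundle make the image of the period map algebraic \cite{BBT}, just as modular forms do for Shimura varieties \cite{BB}.

One recovers in this way the Shafarevich map of Koll\'ar and Campana \cite{Kol,Cam,Zuo}, whose general fibres are the largest subvarieties with finite monodromy.
Without integrality the fibres of the period map can be transcendental, as the two foliations of a Hilbert modular surface show.

In positive characteristic, variations of Hodge structure give way to $F$-isocrystals.
There is no period domain in general, but there is a Newton polygon.
For abelian varieties, the Hasse invariant is a section of an ample line bundle, so the ordinary locus has many functions.
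Such invariants exist in great generality for Shimura varieties \cite{GK}.

Much less is known for an arbitrary $F$-isocrystal.
Tsuzuki studied the number of points of a curve at which the polygon jumps \cite{Tsu}.
D'Addezio computed the monodromy on the open Newton stratum \cite{DAd}, and with van Hoften the local monodromy \cite{DvH}.
These results do not tell how positive the jumping locus is in higher dimension.

Mu\~noz--Bertrand has described $F$-isocrystals as locally projective modules over the Witt vectors, with a connection and a global Frobenius structure \cite{MB}.
Our starting point is to ask what this module says about the geometry of the base.

Let $E$ be a semisimple $F$-isocrystal on a smooth projective variety $X$ over a finite field, and let $U$ be its open Newton stratum.
Say that a simple factor of the monodromy Lie algebra is of Shimura type if its generic slopes lie in $[-1,1]$, and the positive ones have a sum strictly between $0$ and $\dim X$.
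We prove in theorem \ref{main} that if there is no such factor, then $U\to\Spec\cO(U)$ is projective over a dense open subset.
If there is no unit-root factor either, this morphism is the Shafarevich map of $E$.
We assume neither a Torelli property, nor ordinarity, nor rationality of Frobenius traces, nor a bound on $p$.
Hilbert modular foliations show that the exception is needed.

For instance, suppose that $E$ has full symplectic monodromy, that two slopes of one fibre differ by more than $1$, and that $X$ is not covered by curves with finite monodromy.
Then $X\setminus U$ supports a big divisor, and the rational curves of $X$ are not Zariski dense.

The proof has two halves.
The first one replaces Griffiths' curvature computation.
The determinant of Frobenius on a lattice, in the sense of Bhatt and Scholze \cite{BS}, is a nef line bundle.
Gauss norms of $p$-adic periods give it a semipositive metric with a logarithmic pole, unless $E$ is constant along a formal germ.
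This is modelled on Demailly's approach to Seshadri constants \cite{Dem}, and on the use of harmonic maps to buildings in the complex Shafarevich problem \cite{Eys}.
The second half controls the Zariski closure of such a germ.
It follows the idea of Ax \cite{Ax}, with Frobenius towers as in \cite{AV}, and is close in spirit to Chai's study of Tate-linear subvarieties \cite{Cha}.

Our result is generic and concerns projective bases.
We do not obtain semiampleness, and we do not treat overconvergent $F$-isocrystals on open varieties.

\section{Monodromy}

In all that follows, $k$ is an algebraically closed field of characteristic $p$, $X$ is a smooth projective $k$-variety of dimension $d$, and $(E,\phi)$ is a convergent $F$-isocrystal of rank $n$ on $X$.
Varieties are integral.
We write $U$ for the open set where the Newton polygon of $E$ is the generic one.
The letter $\kappa$ stands for an algebraically closed extension of $k$.
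A point of $X(\kappa)$ is \emph{generic} if it lies over the generic point of $X$.

We use freely the following facts \cite{Kat,Ked2}.
Newton polygons rise under specialisation.
On a smooth variety, restriction of $F$-isocrystals to a dense open set is fully faithful, and isoclinic objects correspond to continuous representations of the fundamental group.
A constant polygon yields a filtration with increasing slopes, which splits over the perfection.
Isocrystals on proper schemes satisfy descent along proper surjections \cite[theorem 5.1]{Laz}.

An exact sequence of $F$-isocrystals on a $\kappa$-variety splits as soon as the underlying sequence of isocrystals does.
Indeed, the spaces of morphisms of isocrystals are $F$-isocrystals over $\kappa$, and these form a semisimple category.

\begin{enonce}{Lemma}\label{split}
If the isocrystal underlying $E|_U$ is semisimple, then $U=X$.
This applies when $E$ has finite monodromy.
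\end{enonce}
\begin{proof}
The slope filtration splits on $U$, and the projectors extend to $X$.
Their images are generically isoclinic, hence isoclinic.
\end{proof}

\begin{enonce}{Definition}
We say that $E$ is \emph{totally semisimple} if its pullback to every smooth projective $k$-variety is semisimple as an isocrystal.
\end{enonce}

\begin{enonce}{Example}
Let $k=\overline{\mathbb F}_p$, and assume that $E$ comes from a finite field over which it is pure or semisimple.
Then $E$ is totally semisimple.
Indeed, irreducible objects are twists of pure ones \cite{AE}, purity is stable under pullback, and pure objects are geometrically semisimple \cite[theorem 4.3.1]{AC}.
This includes the cohomology of smooth projective families over $X$.
\end{enonce}

Monodromy groups are always those of the underlying isocrystals.
For the rest of this section we assume that $E$ is semisimple.
The Lie algebra of its monodromy group is then a sub-$F$-isocrystal $\fg(E)$ of $\mathcal End(E)$ with reductive fibres.
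Elements of non-zero slope are nilpotent, so the centre is unit-root.

Consider the endomorphisms of $\fg'=[\fg(E),\fg(E)]$ which commute with the adjoint action.
They form an $F$-isocrystal in finite \'etale algebras.
It is unit-root, because such an algebra has no non-trivial grading by $\mathbb Q$.
It is therefore a local system of \'etale $\mathbb Q_p$-algebras, and becomes constant on a finite \'etale cover of $X$.
There its primitive idempotents cut $\fg'$ into ideals, which we call the \emph{factors} of $E$.
Every Frobenius stable ideal of a geometric fibre of $\fg'$ is a sum of fibres of factors.
By the Killing form, the slopes of a factor are symmetric about $0$.

\begin{enonce}{Definition}
For a factor $\fh$, let $\ell(\fh)$ be the sum of its positive generic slopes, with multiplicities.
We say that $\fh$ is \emph{of Shimura type} if its generic slopes lie in $[-1,1]$ and $0<\ell(\fh)<\dim X$.
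\end{enonce}

\begin{enonce}{Proposition}\label{normal}
The formation of $\fg(E)$ commutes with extension of $k$, with pullback to a smooth projective alteration, and with restriction to a smooth hyperplane section of positive dimension.

If $Y$ is a smooth projective $\kappa$-variety and the image of $Y\to X_\kappa$ contains a generic point, then $\fg(E|_Y)$ is an ideal of $\fg(E)|_Y$.
\end{enonce}
\begin{proof}
Take a base point in $X(k)$.
The monodromy group over $\kappa$ is stable under $\operatorname{Aut}(\kappa/k)$.
It is thus the stabiliser of a line defined over $W(k)[1/p]$ in a tensor construction on the fibre.
The coordinates of a formal horizontal section through this line have ratios which are meromorphic on the lift of any affine neighbourhood, over $W(\kappa)[1/p]$.
Applying continuous linear forms shows that they are meromorphic over $W(k)[1/p]$.
So the line comes from a subobject over $k$, and the group does not change.

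The overconvergent monodromy group is unchanged by restriction to a dense open set \cite[theorem 5.2.1 and proposition 5.3.1]{Ked1} and by finite universal homeomorphisms \cite{Laz}.
Its Lie algebra is unchanged by finite \'etale covers.
By \cite{LP}, overconvergent fundamental groups satisfy the Lefschetz theorem, and form an exact homotopy sequence for a smooth projective morphism with connected fibres over a smooth base.
The case of $\mathbb P^m_X\to X$ now shows that $\fg(E)$ commutes with every dominant morphism from a smooth variety.

Finally, $Y$ is the fibre at a $\kappa$-point of a smooth projective family over a smooth $k$-variety, whose total space dominates $X$.
The homotopy sequence gives the last assertion.
\end{proof}

We shall need the following result of D'Addezio \cite[theorem 1.1.1]{DAd} and D'Addezio--van Hoften \cite[theorem II and \S3]{DvH}.

\begin{enonce}{Theorem}\label{parabolic}
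The monodromy group of $E|_U$ is the stabiliser of the slope filtration in the monodromy group of $E$.
Its unipotent radical is the monodromy group of $E$ over the separable closure of $k(X)$.
\end{enonce}

The Lie algebra of this radical is the part of negative slopes of $\fg(E)|_U$.

\section{Lattices}

Let $T$ be a perfect scheme over $X$.
Evaluating $E$ on Witt vectors gives a locally finite projective $W(\cO_T)[1/p]$-module $E_T$, with an isomorphism $\phi\colon\Fr^*E_T\to E_T$.
It is a base change of the module considered in \cite{MB}.

\begin{enonce}{Definition}
A \emph{lattice} on $T$ is a finite locally free $W(\cO_T)$-submodule $M\subset E_T$ such that $M[1/p]=E_T$.
A lattice on a reduced scheme over $X$ is a lattice on its perfection.
\end{enonce}

Perfect rings are reduced, so inclusions of lattices can be checked at generic points.
We write line bundles additively.
Those on the perfection of a variety $V$ form the group $\operatorname{Pic}(V)[1/p]$.

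Bhatt and Scholze proved that the lattices lying between two given ones in a free module are parametrised by the perfection of a projective scheme \cite[theorem 1.1]{BS}.
They also attach to two lattices a line bundle $\det(M:M')$ \cite[theorem 5.7]{BS}.
It is additive in chains, commutes with base change, and equals $\det(M/M')$ when $pM\subset M'\subset M$.
We put $L_M=\det(M:\phi\Fr^*M)$, so that:
\begin{equation}\label{change}
L_{M'}=L_M+(p-1)\det(M:M').
\end{equation}

\begin{enonce}{Proposition}\label{lattice}
After replacing $X$ by a smooth projective alteration, there is a lattice $M$ on $X$ such that $L_M|_U$ is torsion.
On a smooth curve, any lattice at the generic point extends.
\end{enonce}
\begin{proof}
Let $b$ be a common denominator of the generic slopes.
Representations of a profinite group have stable lattices.
So there is a lattice $M=\bigoplus_\lambda M_\lambda$ on $U$ with $\phi^b\Fr^{b*}M_\lambda=p^{b\lambda}M_\lambda$.
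We get:
\[(1+p+\dots+p^{b-1})L_M=\sum_\lambda b\lambda\det(M_\lambda/pM_\lambda).\]
Each determinant on the right is killed by $p^b-1$.

On an affine open set $V\subset X$, write the module attached to $E$ as the image of an idempotent $e$ in a free module.
Complete the generic fibre of $M$ to an $e$-stable lattice of this free module.
By projectivity it extends to a modification of $V$, and to $V$ itself if $V$ is a smooth curve.
The extension is still $e$-stable, and its image under $e$ extends $M$.
These extensions are unique, so they glue on an alteration of $X$ which dominates the modifications for a finite affine cover.
\end{proof}

\begin{enonce}{Proposition}\label{nef}
Let $C$ be a smooth projective $\kappa$-curve mapping to $X$, and $M$ a lattice on $C$.
Then $\deg L_M\geqslant0$, and every subbundle of $M/pM$ or of its dual has degree at most $\deg L_M/(p-1)$.
\end{enonce}
\begin{proof}
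Put $M_i=\phi^i\Fr^{i*}M$, and choose $a$ such that $p^{ai}M\subset M_i\subset p^{-ai}M$ for all $i\geqslant0$.
Since $L_{pM}\cong L_M$, formula \eqref{change} gives $\deg(M/pM)=0$.

Fix $i$.
For $|j|\leqslant ai$, let $N_j$ be the lattice whose generic fibre is that of $M_i+p^jM$.
These lattices decrease from $p^{-ai}M$ to $M_i$.
The quotient $N_j/N_{j+1}$ is killed by $p$, finitely presented and of constant fibre rank, so it is a vector bundle.
It receives a generically surjective map from $M/pM$.
Its degree is thus at least $-c$, for some $c\geqslant0$ depending only on $M/pM$.
Therefore:
\[(1+p+\dots+p^{i-1})\deg L_M=\deg\det(p^{-ai}M:M_i)\geqslant-2aic.\]
Letting $i$ grow gives $\deg L_M\geqslant0$.

If $Q$ is a quotient bundle of $M/pM$, apply this to the lattice $M'=\ker(M\to Q)$.
By \eqref{change} we get $\deg Q\geqslant-\deg L_M/(p-1)$, which gives both remaining bounds.
\end{proof}

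Until the end of section \ref{germs}, we assume that a lattice $M$ as in proposition \ref{lattice} is given on $X$, and we write $L=L_M$.
It is nef.
A \emph{tensor lattice} $N$ is a module built from the $\Fr^{i*}M$, $i\in\mathbb Z$, by sums, tensor products and duals.
A \emph{tensor} is a global section of some $N[1/p]$.
It has a $p$-adic valuation at each point of $X$, which is upper semicontinuous.

The minors of size $j$ of $\phi^i$ are the coordinates of a tensor.
Its valuation, divided by $i$, tends to the sum of the $j$ smallest slopes \cite{Kat}.
So the valuations of tensors determine the Newton polygon.

\begin{enonce}{Corollary}\label{bounded}
For every tensor lattice $N$ there is $c_N>0$ such that, on any curve $C$ as above, the line subbundles of $N/pN$ have degree at most $c_N\,L\cdot C$.
If $L\cdot C=0$, the Newton polygon is constant on $C$.
\end{enonce}
\begin{proof}
Proposition \ref{nef} holds on every finite cover of $C$.
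So $M/pM$ and its dual become nef after twisting by $L/(p-1)$.
Tensor products of nef bundles are nef \cite{Bar}, whence the first assertion.

Let $L\cdot C=0$, and scale a tensor which is non-zero on $C$ so that its generic valuation on $C$ is $0$.
Its reduction is a section of $N/pN$ which cannot vanish anywhere.
Thus all tensors have constant valuation on $C$.
\end{proof}

The next proposition finds a closed subset of $X$ on which $E$ has compact holonomy.
This subset can be singular and reducible.

\begin{enonce}{Proposition}\label{stratum}
Assume that $E$ is totally semisimple.
There is a tensor $s$ such that the set $Z$ where $s$ has non-negative valuation is not empty, and such that the convergent isocrystal $E|_Z$ is isomorphic to $\mathbb L\otimes\cO$ for a lisse sheaf $\mathbb L$ of free $\mathbb Z_{p^b}$-modules on $Z$, for some $b$.
\end{enonce}
\begin{proof}
The sets where some tensor has non-negative valuation are closed, and stable under finite intersections.
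Let $Z$ be minimal among the non-empty ones.
Every tensor has constant valuation on $Z$.
In particular the Newton polygon is constant on $Z$.
Let $b$ be a common denominator of its slopes.

Choose a proper surjection $Z'\to Z$ from a disjoint union of smooth projective varieties.
The slope filtration splits on $Z'$.
The projectors $e_\lambda$ are determined by their fibres, so they descend to $Z$.

Fix a slope $\lambda$, and put $\Phi=p^{-b\lambda}\phi^b$.
For a geometric point $z$ of $Z$, let:
\[\Lambda_z=\sum_{i\in\mathbb Z}\Phi^ie_\lambda M_z,\qquad M_z^{(m)}=\sum_{|i|\leqslant m}\Phi^iM_z.\]
On $Z'$ there is a lattice $M'=\bigoplus M'_\mu$ with $\phi^b\Fr^{b*}M'_\mu=p^{b\mu}M'_\mu$, and $p^cM'\subset M\subset p^{-c}M'$ for some $c$.
Counting lengths, the terms with $|i|\leqslant2cn$ already generate $\Lambda_z$.
For $\mu\neq\lambda$, the module $M^{(m)}_z$ contains $p^{c-mb|\mu-\lambda|}M'_{\mu,z}$.
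If $m$ is large, independently of $z$, it thus contains $e_\mu\Phi^iM_z$ for all $|i|\leqslant2cn$.
It follows that $e_\lambda M_z^{(m)}=\Lambda_z\subset M_z^{(m)}$.

The maximal minors of the map $\bigoplus_{|i|\leqslant m}\Fr^{bi*}M\to M[1/p]$ given by the $\Phi^i$ form a tensor, so their minimal valuation is constant on $Z$.
By Cramer's rule, the image of this map over $Z$ is a lattice $M^{(m)}$ with fibres $M^{(m)}_z$.
By the above, $e_\lambda M^{(m)}$ is a direct summand on which $\Phi$ is bijective.
Its $\Phi$-invariants form a lisse $\mathbb Z_{p^b}$-sheaf $\mathbb L_\lambda$ on $Z$.

On $Z'$ we have an isomorphism $\mathbb L_\lambda\otimes\cO\cong e_\lambda E$ which is the tautological one on fibres.
It therefore descends to $Z$, and we take $\mathbb L=\bigoplus\mathbb L_\lambda$.
\end{proof}

\section{Periods}

In this section, $E$ is totally semisimple and $s$, $Z$, $\mathbb L$ are as in proposition \ref{stratum}.
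A \emph{valued field} is an algebraically closed extension $K$ of $k$, complete for a non-trivial absolute value which is trivial on $k$.
For $0<r<1$, the Gauss norm on $W(\cO_K)[1/p]$ is:
\[\Bigl|\sum_jp^j[a_j]\Bigr|_r=\max_j|a_j|r^j.\]
Let $\mathbf B^+$ be the completion for all these norms.
For $b\in\mathbf B^+$, the number $\log^+|b|_r=\max(0,\log|b|_r)$ is a non-increasing function of $r$.
It vanishes for all $r$ exactly when $b\in W(\cO_K)$ \cite[\S1.10]{FF}.

A point $x\in X(K)=X(\cO_K)$ has a reduction $\bar x$, and a free $W(\cO_K)$-module $M_x$.
We put $E_x=M_x\otimes\mathbf B^+$.
Norms of vectors and of linear maps are computed in bases of the lattices.

We consider two horizontal sections $\tau$ of $\mathcal Hom(\mathrm{pr}_1^*E,\mathrm{pr}_2^*E)$, each defined on a pro-finite \'etale cover $\widetilde Q$ of a closed set $Q\subset X\times X$.
The first is the identity, with $\widetilde Q=Q$ the diagonal.
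The second is the universal isomorphism on $\widetilde Q=\operatorname{Isom}(\mathrm{pr}_1^*\mathbb L,\mathrm{pr}_2^*\mathbb L)$, with $Q=Z\times Z$.
Let $f=(f_1,\dots,f_l)$ be local equations of $Q$.

\begin{enonce}{Lemma}\label{approx}
The section $\tau$ has a value $E_y\to E_x$ at every point $(y,x)\in X(K)^2$ whose reduction is lifted to $\widetilde Q$.

Fix $r,\eta<1$.
Locally on $X\times X$, choose bases of the lattices.
There are an \'etale algebra lifting a finite level of $\widetilde Q$, and finitely many matrices $a_j$, $j<0$, over its perfection, such that for all $K$ and all such points with $|f|\leqslant\eta$:
\[\Bigl|\tau-\sum_jp^j[a_j]\Bigr|_r\leqslant1.\]
In particular $\log^+|\tau|_r=\max\bigl(0,\max_j(\log|a_j|+j\log r)\bigr)$.
\end{enonce}
\begin{proof}
Take a smooth formal lift $\mathcal A$ of an affine open set, with a Frobenius lift, and lift $f$ to $\mathcal A$.
Let $\widetilde{\mathcal A}$ be the $(p,f)$-adically complete lift of $\widetilde Q$.
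A point as in the statement gives a morphism $\widetilde{\mathcal A}\to W(\cO_K)$, under which $|f|_r\leqslant\max(\eta,r)$.
Choose $m$ with $\max(\eta,r)^m<r$.

On the closed tube $|f|^m\leqslant|p|$ we can write $\tau=\sum_{i\geqslant0}p^{-i}\tau_i$.
Here the coefficients of $\tau_i$ on a fixed set of generators lie in $p^{-c}(f)^{mi}\widetilde{\mathcal A}$, for some $c$.
This series converges for $|\cdot|_r$, uniformly in the point.
The Taylor isomorphisms show that its sum does not depend on the choices.

Truncate the series, and approximate the remaining coefficients at a finite level.
Then take Teichm\"uller expansions in the chosen bases, and drop the terms with $j\geqslant0$.
\end{proof}

In the first case we write $\delta(x,y)=|f(y,x)|$.
When $\delta(x,y)<1$ we obtain the \emph{parallel transport} $\tau_{x,y}\colon E_y\to E_x$, which commutes with Frobenius.
We call it \emph{integral} if it maps $M_y$ into $M_x$.
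In the second case we obtain $\tau_{x,y,\gamma}$ for every isomorphism $\gamma\colon\mathbb L_{\bar y}\to\mathbb L_{\bar x}$.
It equals $\tau_{x,y}$ when $\bar x=\bar y$ and $\gamma$ is the identity.

Now let $K$ be the completed algebraic closure of $k((u))$.
Let $C$ be a smooth projective $K$-curve mapping to $X_K$.
A point $\xi$ of type $2$ of the Berkovich space $C^\an$ has a smooth projective residue curve $C_\xi\to X$, whose closed points are the directions at $\xi$.
If $|a(\xi)|=1$, the slope of $\log|a|$ in a direction $v$ is minus the order at $v$ of the reduction of $a$ \cite[\S5]{BPR}.
A semistable model of $C$ mapping to $X_{\cO_K}$ gives:
\begin{equation}\label{mass}
\sum_\xi L\cdot C_\xi=L\cdot C.
\end{equation}

\begin{enonce}{Definition}
Let $c\geqslant0$.
A continuous function on an open subset of $X_K^\an$ is \emph{$c$-subharmonic} if its pullback to every curve $C$ has the following properties.
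It is locally constant off a locally finite graph, and piecewise affine on this graph.
The sum of its outgoing slopes is at least $-c\,L\cdot C_\xi$ at each point $\xi$ of type $2$, and at least $0$ at each point of type $3$.
\end{enonce}

This condition is local and stable under maxima.
The constants add up under sums.
We use the same definition on finite \'etale covers of open sets.

Fix $t\in X(K)$ with $\bar t\in Z$, and $r\notin|K^\times|$.
The automorphisms $\gamma$ of $\mathbb L_{\bar t}$ with $|\gamma-1|_r<1$ on $E_t$ form an open subgroup $\Gamma$.
The finite \'etale cover $\operatorname{Isom}(\mathbb L_{\bar t},\mathbb L)/\Gamma$ of $Z$ lifts to a finite \'etale cover $\mathcal T'$ of the tube $\mathcal T\subset X_K^\an$ of $Z$.
On curves, such a cover is an isometry on edges and is \'etale on residue curves.
So summing a $c$-subharmonic function over its fibres only multiplies $c$ by its degree.

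\begin{enonce}{Proposition}\label{subharmonic}
Let $r\notin|K^\times|$.
The function $g=\log^+|\tau_{x,t,\gamma}|_r$ is $\frac1{p-1}$-subharmonic on $\mathcal T'$.
If $s\in N[1/p]$ is a tensor, then $\log^+|s|_r$ is $c_N$-subharmonic on $X_K^\an$.
\end{enonce}
\begin{proof}
By the choice of $\Gamma$, the function $g$ is defined on $\mathcal T'$.
By lemma \ref{approx} it is continuous, piecewise affine on curves, and convex at points of type $3$.
Let $\xi$ be of type $2$.
If $g(\xi)=0$, all the slopes are non-negative.

Assume that $g(\xi)>0$.
As $|K^\times|$ is divisible and does not contain $r$, exactly one term $p^j[a_j]$ of lemma \ref{approx} has maximal norm at $\xi$.
Choose $\alpha\in K$ with $|\alpha|=|a_j(\xi)|$, and let $\bar a$ be the reduction of $a_j/\alpha$ at $\xi$.
The pair $(j,\bar a)$ only depends on $\tau$ modulo matrices of smaller norm.
It is therefore invariant under $\Gamma$, and a change of basis of $M$ acts on $\bar a$ through its reduction modulo $p$.
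So $\bar a$ is a non-zero rational section of $(M/pM)^{\oplus n}$ on the perfection of $C_\xi$.

Given a direction $v$, use a chart containing its image in $X$.
Near $\xi$ in this direction we have $g=\log|a_j|+j\log r$, so the slope is $-\operatorname{ord}_v(\bar a)$.
The sum of the slopes is thus minus the degree of the line subbundle spanned by $\bar a$, and proposition \ref{nef} applies.

The proof for $s$ is the same, using its Teichm\"uller expansion and corollary \ref{bounded}.
\end{proof}

\section{Constant germs}\label{germs}

We call a ring $R$ \emph{admissible} if it is either $\kappa[[z_1,\dots,z_m]]$, or a separably closed field with a finite $p$-basis such that $\bigcap_iR^{p^i}=\kappa$.
Isocrystals on $R$ form a Tannakian category over $W(\kappa)[1/p]$ \cite[corollary 3.3.3]{Dri}.

Let $\mathcal E$ be an $F$-isocrystal on $R$ with a slope filtration.
Its graded pieces are constant.
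So its monodromy group $G_R$ is unipotent, and $\fn=\Lie G_R$ has negative slopes.
Let $D$ be the dual of $\fn/[\fn,\fn]$.
It is the group $\operatorname{Ext}^1(\mathbf1,\mathbf1)$ in the Tannakian category generated by the isocrystal $\mathcal E$.
It is thus a Frobenius stable subspace of $H^1_{\mathrm{cris}}(R)[1/p]$, and this category contains a universal extension:
\[0\to\mathbf1\to\mathcal E'\to D\to0.\]
Its class is fixed by Frobenius, so it is an extension of $F$-isocrystals.

The bound below is the local form of the theorem of Drinfeld and Kedlaya on gaps between slopes \cite{DK}.

\begin{enonce}{Lemma}\label{dieudonne}
The slopes of $D$ lie in $(0,1]$.
There is a connected $p$-divisible group $H$ over $\kappa$ such that $\mathcal E'$ is the contravariant Dieudonn\'e isocrystal of an extension $a\in\operatorname{Ext}^1_R(\mathbb Q_p/\mathbb Z_p,H)$.
The image of $a$ in any non-zero $p$-divisible quotient of $H$ is not zero.
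\end{enonce}
\begin{proof}
Consider the de Rham complex of a lift of $R$.
By the Cartier isomorphism, Frobenius maps it quasi-isomorphically onto the subcomplex of $i$-forms $\omega$ with $p^i\mid\omega$ and $p^{i+1}\mid d\omega$, as in \cite[\S8]{BO}.
Multiplication by $p$ sends functions and closed $1$-forms into this subcomplex.
This gives an additive operator $V$ on $H^1_{\mathrm{cris}}(R)$ with $V\phi=p$.

If $\phi^b\omega=p^c\omega$ with $c>b$, then $p^b(1-p^{c-b}V^b)\omega=0$.
As $H^1_{\mathrm{cris}}(R)$ is derived $p$-complete, $\omega$ is torsion.
So the slopes of $D$ are at most $1$.

Choose a Dieudonn\'e lattice in $D$.
After scaling it by a large power of $p$, the extension $\mathcal E'$ comes from an extension of Dieudonn\'e crystals.
Over $R$ these are equivalent to $p$-divisible groups \cite[main theorem 1]{dJ}.
The last assertion restates the injectivity of $D\to H^1_{\mathrm{cris}}(R)[1/p]$.
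\end{proof}

\begin{enonce}{Definition}
A \emph{constant germ} of $E$ is a non-constant $\kappa$-morphism $\Spec\kappa[[z_1,\dots,z_m]]\to X_\kappa$ which sends the closed point to a generic point, and on which the isocrystal $E$ is trivial.
\end{enonce}

\begin{enonce}{Proposition}\label{isolated}
Assume that $E$ has no constant germ, and let $t\in X(K)$ be generic.
There is $\delta_0>0$ such that $\tau_{x,t}$ is not integral for any point $x$, over any valued extension of $K$, with $0<\delta(x,t)\leqslant\delta_0$.
\end{enonce}
\begin{proof}
Assume that $\tau_{x_i,t}$ is integral, with $\delta(x_i,t)\neq0$ tending to $0$.
Each $(t,x_i)$ defines a multiplicative seminorm bounded by $1$ on the ring of an affine neighbourhood of $(\bar t,\bar t)$.
Raise it to the power which makes $\delta=1/2$.
These exponents tend to $0$.
The space of such seminorms with $\delta=1/2$ is compact, and by lemma \ref{approx} integrality is a closed condition on it.
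A cluster point gives a valued field $K'$ and distinct points $x,y\in X(K')$ such that $\tau_{x,y}$ is integral.
Moreover $y$ embeds $k(X)$ in $K'$ with the trivial absolute value.

Let $\kappa\subset\cO_{K'}$ be the algebraic closure of $k(X)$.
The point $x$ is a local morphism from the completion of $X_\kappa$ at $y$ to $\cO_{K'}$.
Allowing $\kappa$ to grow inside $\cO_{K'}$, factor it by local $\kappa$-morphisms through $R=\kappa[[z_1,\dots,z_m]]$, with $m$ minimal.

We claim that $R\to\cO_{K'}$ is injective.
Otherwise let $\mathfrak p$ be its kernel.
By Gabber's theorem \cite[expos\'e VII, th\'eor\`eme 1.1]{ILO}, $\Spec R/\mathfrak p$ has a cover for the alteration topology by regular schemes.
Our valuation lifts to one of them.
The completed local ring at its centre is a power series ring in fewer than $m$ variables, over a field containing $\kappa$.
Replacing this field by its algebraic closure in $K'$ contradicts minimality.

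Since $E$ has no constant germ, it is not trivial on $R$.
Lemma \ref{dieudonne} gives $\mathcal E'$, $H$ and $a\neq0$.
By Serre--Tate theory \cite[appendix]{Mes}, $a$ is a point of the formal group $H$ with values in $R$, and the splittings of the extension are the compatible systems of $p^j$-th division points of $a$.
By injectivity, $a(x)\neq0$.

There is a unique such system $(a_j)$ over $\cO_{K'}$.
Let $\varpi$ generate the ideal $(z_1,\dots,z_m)\cO_{K'}$.
Modulo $\varpi$ the extension is constant, and the zero system is a second splitting.

The isocrystal $\mathcal E'$ is a subquotient of a sum of tensor powers of $E$, whose determinant is trivial on $R$.
So its parallel transport from $y$ to $x$ is defined over $W(\cO_{K'})[1/p]$.
It commutes with Frobenius, hence respects the slope decompositions.
This says that our two splittings induce the same map of Dieudonn\'e modules over $A_{\mathrm{cris}}(\cO_{K'}/\varpi)[1/p]$, which contains $\mathbf B^+$.
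The Dieudonn\'e functor over $\cO_{K'}/\varpi$ is fully faithful up to isogeny \cite[theorem A]{SW}, so they are equal.
Thus $a(x)=p^ja_j$ with $a_j\equiv0\pmod\varpi$ for all $j$.
This forces $a(x)=0$, a contradiction.
\end{proof}

\section{Working with inseparable extensions}

In this section, $\Sigma\subset\Theta$ are admissible fields with the same field $\kappa$, and $\Sigma\neq\kappa$.
We write $d(\Sigma)=\dim\Omega^1_\Sigma$, which is positive.
Let $\mathcal E$ be an $F$-isocrystal on $\Sigma$ with a slope filtration, and assume that it is trivial as an isocrystal on $\Theta$.
Horizontal sections over $\Theta$ will be our fibre functor.

We keep the notations $\fn$, $D$, $H$ and $a$ of lemma \ref{dieudonne}, and let $h=\dim H$ be the sum of the slopes of $D$.
Over a field, an extension of $\mathbb Q_p/\mathbb Z_p$ by $H$ is a torsor under $T_pH$, and the group of these has no torsion.
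In particular $a$ vanishes over $\Theta$.

\begin{enonce}{Lemma}\label{torsor}
After lifting $a$ along an isogeny of $H$, there are fields $\Sigma_*\subset\Sigma'\subset\Theta$, with $\Sigma^{p^i}\subset\Sigma_*\subset\Sigma$ for some $i$, such that $\Spec\Sigma'\to\Spec\Sigma_*$ is a $T_pH$-torsor inducing $a$.
Moreover, $d(\Sigma')\leqslant d(\Sigma)-h$.
\end{enonce}
\begin{proof}
Every symmetric Newton polygon with slopes in $[0,1]$ is that of an abelian variety.
So there is an abelian variety $A$ over $\kappa$ whose formal group is a product $H\times H'$.
The kernels of the powers of Frobenius give:
\[H^1(\Sigma,T_pH)\oplus H^1(\Sigma,T_pH')=\varprojlim_iA(\Sigma)/A(\Sigma^{p^i}).\]
Represent $a$ by points $a_i\in A(\Sigma)$ with $a_{i+1}-a_i\in A(\Sigma^{p^i})$.

Let $\mathfrak l\subset\Lie A$ be the smallest $\kappa$-subspace with $da_1\in\mathfrak l\otimes\Omega^1_\Sigma$.
Its annihilator is stable under the Cartier operator, so $\mathfrak l$ is the Lie algebra of a subgroup of height one.
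For any such subgroup $J$, we have $\mathfrak l\subset\Lie J$ if and only if the image of $a_1$ lies in $(A/J)(\Sigma^p)$.
This holds if and only if $a$ lifts along the isogeny $(A/J)^{(1/p)}\to A$.
Taking for $J$ the Frobenius kernel of $H$, we find $\mathfrak l\subset\Lie H$.

If this inclusion is strict, we lift $a$ along the isogeny attached to $\mathfrak l$.
This strictly enlarges the Dieudonn\'e lattice of $H$ in $D$.
Should the process go on forever, the union of these lattices would contain a non-zero subisocrystal.
The image of $a$ in the corresponding quotient of $H$ would be infinitely divisible by $p$, hence zero, against lemma \ref{dieudonne}.
So we may assume that $\mathfrak l=\Lie H$.

Let $\Sigma_0=\Sigma$, and let $\Sigma_i$ be generated over $\Sigma^{p^i}$ by the coordinates of $a_i$.
As $a$ vanishes over $\Theta$, we have:
\[\Sigma_{i+1}=\Sigma_i^p(a_{i+1})\subset\Sigma_i\subset\Theta^{p^i}.\]
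In particular $\bigcap\Sigma_i=\kappa$.
The $a_j$ with $j\geqslant i$ descend $a$ to $\Sigma_i$.
The component of the descended class in $H'$ is killed by a power of Frobenius, so it is still zero.

Let $P_i$ be the kernel of $a_{i+1}^*\colon(\Lie A)^\vee\otimes\Sigma_i\to\Omega^1_{\Sigma_i}$.
Its codimension is $\log_p[\Sigma_{i+1}:\Sigma_i^p]$, and it contains $(\Lie H)^\perp$ by the criterion above.
The subspaces $P_i\otimes\Sigma$ decrease with $i$, so they are eventually equal.
Their common value is defined over every $\Sigma_i$, hence over $\kappa$.
Since it lies in $P_0$ and $\mathfrak l=\Lie H$, it is $(\Lie H)^\perp\otimes\Sigma$.
Thus there is $i$ such that $[\Sigma_{j+1}:\Sigma_j^p]=p^h$ for all $j\geqslant i$.

Put $\Sigma_*=\Sigma_i$ and $\Sigma'=\bigcup_j\Sigma_{i+j}^{1/p^j}\subset\Theta$.
Over $\Sigma_*$, the class $a$ induces a torsor under the kernel of $\Fr^j\colon H^{(1/p^j)}\to H$.
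This torsor has degree $p^{jh}$, and so has its residue field $\Sigma_{i+j}^{1/p^j}$.
It is therefore the spectrum of that field, which proves the first assertion.
Each step of the tower has exponent one and degree $p^h$, so it induces a map of rank $d(\Sigma)-h$ on differentials.
This proves the second assertion.
\end{proof}

Frobenius gives morphisms $\Sigma\to\Sigma_*\to\Sigma$.
So $\mathcal E$ descends to $\Sigma_*$, with the same monodromy group and the same space $D$.

\begin{enonce}{Lemma}\label{drop}
The monodromy group of $\mathcal E$ over $\Sigma'$ is the derived group of $G_\Sigma$.
\end{enonce}
\begin{proof}
Write $G=G_{\Sigma_*}$ and $G'=G_{\Sigma'}$.
The extension $\mathcal E'$ splits over $\Sigma'$, so $G'\subset[G,G]$.

Let $S$ be the ring of functions on $T_pH$.
It is quasiregular semiperfect, so $A_{\mathrm{cris}}(S)$ has no $p$-torsion \cite[theorem 8.14]{BMS}.
Put $\mathbb B=A_{\mathrm{cris}}(S)[1/p]$.
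Let $\mathcal V$ be the isocrystal attached to a representation $V$ of $G$.
Each projection identifies $\Sigma'\otimes_{\Sigma_*}\Sigma'$ with $\Sigma'\otimes_\kappa S$.
Since $A_{\mathrm{cris}}(S)$ is topologically free over $W(\kappa)$, each projection gives an isomorphism:
\[H^0_{\mathrm{cris}}(\Sigma'\otimes_{\Sigma_*}\Sigma',\mathcal V)\cong H^0_{\mathrm{cris}}(\Sigma',\mathcal V)\otimes\mathbb B=V^{G'}\otimes\mathbb B.\]
The two isomorphisms differ by an automorphism $\rho$ of $V^{G'}\otimes\mathbb B$, natural in $V$ and compatible with products.
The field $\Sigma'$ is obtained by adjoining successive $p$-th roots, so it lifts to a faithfully flat cover of every thickening of $\Sigma_*$.
By flat descent, the elements of $V^{G'}$ fixed by $\rho$ form $V^G$.

Apply this to the regular representation.
Homogeneous spaces of unipotent groups are affine, and $\rho$ is an automorphism of $(G/G')_{\mathbb B}$ commuting with $G$.
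It is thus a $\mathbb B$-point of $\operatorname{Norm}_G(G')/G'$.
Let $Q$ be the smallest algebraic subgroup containing it.
The $Q$-invariant functions on $G/G'$ are constant, so $Q$ acts transitively.
Hence $G'$ is normal and $G/G'=Q$.

The cocycle condition reads $\rho(\gamma_1+\gamma_2)=\rho(\gamma_1)\rho(\gamma_2)$, for the two universal points of $T_pH$ over $S\otimes S$.
As $T_pH$ is commutative, the two images of $\rho$ in $Q(\mathbb B\otimes\mathbb B)$ commute.
So $Q$ is commutative, and $G'\supset[G,G]$.
\end{proof}

\begin{enonce}{Proposition}\label{ax}
The slopes of $\fn$ lie in $[-1,0)$, and their sum is greater than $-d(\Sigma)$.
\end{enonce}
\begin{proof}
This is clear if $\fn=0$.
Otherwise the slopes of $\fn/[\fn,\fn]$ lie in $[-1,0)$, with sum $-h$.
The field $\Sigma'$ is admissible.
By induction on $\dim\fn$ and the two lemmas, the slopes of $[\fn,\fn]$ lie in $[-1,0)$, with sum greater than $-d(\Sigma')\geqslant h-d(\Sigma)$.
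\end{proof}

\begin{enonce}{Corollary}\label{algebraic}
Assume that $E$ is semisimple with no factor of Shimura type.
Then the Zariski closure of any constant germ is contained in $U_\kappa$.
\end{enonce}
\begin{proof}
Let $Y$ be a smooth projective, generically \'etale alteration of this closure.
Let $\Theta$ be a separable closure of the fraction field of $\kappa[[z_1,\dots,z_m]]$, and $\Sigma\subset\Theta$ that of $\kappa(Y)$.
Both are admissible, and $d(\Sigma)=\dim Y\leqslant\dim X$.

By proposition \ref{normal}, $\fg(E|_Y)$ is reductive, and its derived algebra is a sum of factors of $E$.
These have the same generic slopes on $Y$ as on $X$.
By theorem \ref{parabolic} and proposition \ref{ax}, each such factor $\fh$ has slopes in $[-1,1]$ and satisfies $\ell(\fh)<\dim X$.
It is not of Shimura type, so $\ell(\fh)=0$.
By theorem \ref{parabolic} again, the monodromy group on the open Newton stratum of $Y$ is reductive.
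We conclude with lemma \ref{split}.
\end{proof}

\section{The Shafarevich map}

For a variety $V$, let $\td(V)$ be the transcendence degree of the ring of regular functions on its normalisation.
By Stein factorisation, it is invariant under alterations.
The equality $\td(U)=d$ means that $X\setminus U$ supports a big divisor.

The following is the analogue of Griffiths' bigness theorem.
It holds for factors of all types.

\begin{enonce}{Theorem}\label{big}
If $E$ is totally semisimple and has no constant germ, then $\td(U)=d$.
\end{enonce}
\begin{proof}
The hypotheses pass to alterations.
So we can take $M$ as in proposition \ref{lattice}, and $s$, $Z$ as in proposition \ref{stratum}.
As $L|_U$ is torsion, it suffices to show that $L$ is big.
Let $K$ be the completed algebraic closure of $k((u))$.
Using algebraically independent power series, choose a generic point $t\in X(K)$ with $\bar t\in Z$.

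The coefficients of the negative powers of $p$ in $s$ have absolute value less than $1$ at $t$.
So we can choose $r_0\notin|K^\times|$ close enough to $1$ for $\psi=\log^+|s|_{r_0}$ to vanish near $t$.
Outside the tube $\mathcal T$ of $Z$ we have $\psi\geqslant-\log r_0$.
Fix $\beta>0$ with $3\beta<-\log r_0$.
The set $\{\psi\leqslant3\beta\}$ is then a compact subset of $\mathcal T$.

We first create a pole at $t$.
Write $\delta=\delta(\cdot,t)$.
Choose $\delta_0<1$ as in proposition \ref{isolated}, such that $\psi=0$ on the polydisc $\Delta=\{\delta\leqslant\delta_0\}$.
At each point of the compact set $\{\delta=\delta_0\}$, the number $\log^+|\tau_{x,t}|_r$ is positive for all small $r$.
By continuity and monotonicity, there are $r\notin|K^\times|$ and $c>0$ such that it exceeds $c$ on this whole set.

Take $\mathcal T'$ and $g$ as in proposition \ref{subharmonic} for this $r$, and embed $\Delta$ in $\mathcal T'$ through $\gamma=1$.
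Since $g(t)=0$, there is $\delta_1<\delta_0$ such that $g<c/2$ on $\{\delta\leqslant\delta_1\}$.
Choose $\varepsilon_1>0$ with $\varepsilon_1\log\delta_1>-c/2$, and put:
\[g'=\begin{cases}
\varepsilon_1\log\delta&\text{on }\{0<\delta\leqslant\delta_1\}\subset\Delta,\\
\max(g-c,\varepsilon_1\log\delta)&\text{on }\{\delta_1\leqslant\delta\leqslant\delta_0\}\subset\Delta,\\
g-c&\text{on }\mathcal T'\setminus\Delta.
\end{cases}\]
These formulas agree near $\delta=\delta_1$ and near $\delta=\delta_0$, and $\log\delta$ is $0$-subharmonic.
So $g'$ is $\frac1{p-1}$-subharmonic away from $t$.

We now make this function global.
Let $\widetilde g$ be the sum of $g'$ over the fibres of $\mathcal T'\to\mathcal T$.
Choose $\varepsilon_2>0$ such that $\varepsilon_2|\widetilde g|<\beta$ on the compact set $\{\beta\leqslant\psi\leqslant3\beta\}$, and put:
\[\theta=\begin{cases}
\varepsilon_2\widetilde g+2\beta&\text{on }\{\psi\leqslant\beta\},\\
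\max(\varepsilon_2\widetilde g+2\beta,\psi)&\text{on }\{\beta\leqslant\psi\leqslant3\beta\},\\
\psi&\text{on }\{\psi\geqslant3\beta\}.
\end{cases}\]
Again the formulas agree near the boundaries.
By proposition \ref{subharmonic}, $\theta$ is $c'$-subharmonic on $X_K^\an\setminus\{t\}$ for some $c'>0$.
Near $t$ it is the sum of $\varepsilon_1\varepsilon_2\log\delta$ and of a function which is locally constant near the $K$-points of any curve.

Let $C$ be the normalisation of a curve of $X_K$ with multiplicity $m$ at $t$.
Remove small open discs around the preimages of $t$.
On the rest, $\theta$ is piecewise affine on a finite graph and locally constant off it.
Add up all the outgoing slopes at all the remaining points.
Each segment contributes two opposite slopes, so only the directions towards the poles survive.
They contribute $-\varepsilon_1\varepsilon_2m$.
By \eqref{mass} we obtain:
\[\varepsilon_1\varepsilon_2m\leqslant c'\,L\cdot C.\]
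The nef class $L$ thus has a positive Seshadri constant at $t$.
Hence $L^d>0$, and $L$ is big.
\end{proof}

\begin{enonce}{Theorem}\label{main}
Let $E$ be a totally semisimple $F$-isocrystal on a smooth projective variety $X$, with open Newton stratum $U$.
Assume that $E$ has no factor of Shimura type.
Then there is a non-zero $f\in\cO(U)$ with the following properties.
\begin{enumerate}
\item The $k$-algebra $\cO(U)[1/f]$ is of finite type, and the morphism
\[\pi\colon U_f\to\Spec\cO(U)[1/f]\]
is projective, with connected fibres.
\item A complete curve meeting $U_f$ lies in a fibre of $\pi$ if and only if the Newton polygon of $E$ is constant on it.
\item If $\fg(E)$ is semisimple with no unit-root factor, this holds if and only if $E$ has finite monodromy on the normalisation of the curve.
\end{enumerate}
\end{enonce}
\begin{proof}
Let $Y\subset U_\kappa$ be a complete subvariety containing a generic point, whose dimension $e$ is as large as possible when $\kappa$ varies.
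Regular functions are constant on $Y$, so $\td(U)\leqslant d-e$.
We first prove that equality holds, and we may assume that $e<d$.

Take the closure of the point $[Y]$ in the Hilbert scheme of $X$, cut it by general hyperplanes down to dimension $d-e$, and normalise.
We get a flat projective family $q\colon\mathcal Y\to B$ over a normal projective variety, and an alteration $\nu\colon\mathcal Y\to X$.
The geometric generic fibre of $q$ is integral and lies in $U$.

We claim that the Newton polygon is constant on every fibre of $q$.
Both $e$ and $\td(U)$ are invariant under alterations, so we may assume from the start that $X$ carries a lattice as in proposition \ref{lattice}.
The nef class $L$ is numerically trivial on the generic fibre.
By flatness, it has degree zero against a polarisation on each component of each fibre, and is thus numerically trivial there.
The fibres are connected, and the claim follows from corollary \ref{bounded}.
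So $\nu^{-1}(U)=q^{-1}(B^\circ)$ for an open set $B^\circ\subset B$.

Let $S\subset X$ be a general complete intersection of dimension $d-e$.
By Bertini's theorem, $S'=\nu^{-1}(S)_{\mathrm{red}}$ is an alteration of both $S$ and $B$.
By proposition \ref{normal}, $E|_S$ has no factor of Shimura type.

Assume that $E|_S$ has a constant germ.
By corollary \ref{algebraic}, a complete curve of $(S\cap U)_\kappa$ passes through a generic point of $S$.
Lift it to $S'$ and project it to $B$.
This gives a complete curve of $B^\circ_\kappa$ through a generic point of $B$.
Its preimage in $\mathcal Y_\kappa$ is complete, irreducible of dimension $e+1$, and lies over $U$.
After enlarging $\kappa$, it contains a generic point of $\mathcal Y$, at which $\nu$ is quasi-finite.
This contradicts the maximality of $e$.

Theorem \ref{big} therefore applies to $S$, and we find:
\[\td(U)=\td(\nu^{-1}(U))\geqslant\td(B^\circ)=\td(S\cap U)=d-e.\]

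We return to the original variety $X$.
Choose a finitely generated subalgebra $A\subset\cO(U)$ with the same fraction field.
This field is algebraically closed in $k(X)$, since $\cO(U)$ is integrally closed in $k(X)$.
So the geometric generic fibre of $U\to\Spec A$ is irreducible of dimension $e$.
It contains $Y$, hence has support $Y$ and is complete.
The morphism is thus projective over some $\Spec A[1/f]$.
Its Stein factorisation gives (1).

A curve as in (2) has constant polygon exactly when it lies in $U$.
All regular functions on $U$ are then constant on it, which gives (2).

For (3), one implication is lemma \ref{split}.
For the other one, let $Y'$ be a smooth projective alteration of $Y$.
By proposition \ref{normal}, $\fg(E|_{Y'})$ is a sum of factors.
The slope filtration exists on all of $Y'$, so the part of negative slopes of $\fg(E|_{Y'})$ is a subobject.
It is then a nilpotent ideal, hence zero.
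As there is no unit-root factor, $\fg(E|_{Y'})=0$.

After changing $f$, the variety $Y'$ spreads out to a smooth projective family whose members cover all the fibres of $\pi$.
By the homotopy sequence of \cite{LP}, the monodromy is finite on all these members.
It is then finite on every curve in a fibre of $\pi$.
\end{proof}

The hypotheses on factors in (3) can often be checked at one point.
They hold if $\fg(E)$ is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$ in its standard representation, and two slopes of some fibre of $E$ differ by more than $1$.
Indeed, the largest generic slope of $\fg(E)$ is then greater than $1$.

\begin{enonce}{Corollary}
In the situation of theorem \ref{main}(3), assume that no curve through a generic point has finite monodromy.
Then $\pi$ is birational, and $X\setminus U$ supports a big divisor.
There is a proper closed subset of $X$ which contains all the complete curves with constant Newton polygon.
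It contains the image of every non-constant morphism from $\mathbb P^1$ or from an abelian variety.
\end{enonce}
\begin{proof}
The generic fibre of $\pi$ is a point, so $\pi$ is an isomorphism for a suitable $f$.
The closed subset is $X\setminus U_f$.
Every $F$-isocrystal on an abelian variety has constant polygon \cite{Tsu,DAd2}, and $\mathbb P^1$ is covered by an elliptic curve.
\end{proof}

We can also identify $\pi$ with the map given by the Griffiths bundle.

\begin{enonce}{Corollary}
Let $k=\overline{\mathbb F}_p$, and let $\mathcal X\to X$ be a smooth projective morphism.
Assume that its Hodge sheaves are locally free, that its Hodge spectral sequence degenerates, and that its fibres have torsion-free crystalline cohomology.
Let $E$ be its cohomology in degree $w$.
Assume that the Newton and Hodge polygons agree in degree $w$ for one fibre, and that $E$ has no factor of Shimura type.

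Then $\pi$ is birational to the Iitaka fibration of the Griffiths bundle $\bigotimes_{i=1}^w\det\operatorname{Fil}^i\mathcal H^w_{\mathrm{dR}}$.
\end{enonce}
\begin{proof}
Map each step of the conjugate filtration to the quotient of the same rank of the Hodge filtration.
By the Cartier isomorphism, the product of the determinants is a section of the $(p-1)$-th power of the Griffiths bundle.
By the theorem of Mazur and Ogus \cite[\S8]{BO}, it is invertible exactly where the two polygons agree, that is on $U$.
So $\cO(U)$ is the part of degree zero of the section ring, localised at this section.
\end{proof}

\begin{enonce}{Example}
Factors of Shimura type must be excluded from theorem \ref{main}.
Let $X$ be the good reduction of a compact quaternionic Shimura surface, at a prime which splits in its real quadratic field.
The universal abelian scheme gives two totally semisimple $F$-isocrystals $E_1$, $E_2$ of rank $2$, with Hodge line bundles $\omega_1$, $\omega_2$.
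The polygon of $E_i$ jumps along a divisor of class $(p-1)\omega_i$.
The class $\omega_i$ is nef of square zero, and $\omega_1+\omega_2$ is ample.
We have $\fg(E_1)=\mathfrak{sl}_2$, with generic slopes $-1,0,1$.

If (1) held for $E_1$, the fibres of $\pi$ would be curves, with finite monodromy by the proof of (3).
The abelian varieties along such a curve would be isogenous, as their Frobenius eigenvalues show.
A general fibre would then avoid both divisors, which contradicts ampleness.
\end{enonce}

In this example the conclusion is restored by considering $E_1\oplus E_2$, whose Frobenius traces are rational.
Our method does not use such a hypothesis, and it leaves the following problem open.

\begin{enonce}{Question}
Let $E$ be the full cohomology, in one degree, of a smooth projective family over $X$.
Is $\cO(U)$ of finite type, and is $U\to\Spec\cO(U)$ projective, whatever the factors of $E$?
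\end{enonce}

\end{document}
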